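# The Quadratic Barrier Is Local: A Generic Robustness Wrapper for Adaptive Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

Known attacks break cardinality and norm sketches of size $k$ after about $k^2$ adaptive queries. Cohen, Singhal and Stemmer showed that for the bottom-$k$ cardinality sketch, this limit applies only to the number $r$ of queries that share a key. They asked which other sketches have this property.

We show that *every* sketch with numerical answers and independent per-key randomness can be given it. A stateless black-box wrapper answers $t$ adaptive queries from $\sqrt r\cdot\mathrm{polylog}(t)$ copies. This covers HyperLogLog, weighted samples, and $\ell_p$ sketches including AMS, for which the answer was thought to be negative. For composable sketches, each query may also contain $h$ keys of unlimited participation, at an additive cost in $h$. The basis is a new theorem in adaptive data analysis. Over a product distribution, $\tilde O(\sqrt r/\alpha^2)$ samples answer adaptive statistical queries within $\alpha$ whenever each coordinate is read by at most $r$ queries. We prove that for large $r$ and $t$ this is optimal among black-box mechanisms, in both $r$ and $\alpha$.

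## 1 Introduction

A sketch replaces a large set or vector over keys $[n]$ by a short summary, from which a statistic such as the cardinality or a norm can be estimated. The sketching map is drawn at random once and then reused, so that summaries made at different times and places can be merged. The standard designs draw their randomness key by key. Each key receives a priority, a bucket, or a column of random entries [AMS99, Ind06, FFGM07].

If the queries are fixed in advance, $O(\log t)$ independent copies of a sketch answer $t$ of them correctly.

### 1.1 The adaptive setting

An adaptive user chooses each query after seeing the earlier answers, and can thereby learn about the map. The general defense is a *wrapper*, which keeps independent copies of a sketch and combines their estimates with added randomness. The wrappers of Hassidim et al. [HKMMS20] and Blanc [Bla23] use $\tilde O(\sqrt t)$ copies. They come from adaptive data analysis (ADA), where $\tilde O(\sqrt t/\alpha^2)$ samples answer $t$ statistical queries within $\alpha$ [DFH+15, BNS+21]. Gribelyuk et al. [GLL+26] recently improved the ADA bound to the optimal $\tilde O(\sqrt t/\alpha+1/\alpha^2)$.

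**Lower bounds.** The square root is necessary for ADA [HU14, SU15]. It is also necessary for monotone composable cardinality sketches [CNS+24] and for linear $\ell_2$ sketches [CS26]. Against size $k$, both sketch attacks use $\tilde O(k^2)$ queries on $\tilde O(k)$ keys.

### 1.2 Per-key participation

These attacks query the same keys over and over. Cohen, Singhal and Stemmer [CSS25] therefore considered the *participation* $r$, the largest number of queries containing one key. They gave robust estimators for bottom-$k$ sketches of size $\tilde O(\sqrt r/\alpha^2)$, using per-key differential privacy.

Their proof needs a statistic that is a sum of contributions from individual keys. They conjectured extensions to $k$-partition sketches, sublinear frequency statistics and weighted samples. For the AMS sketch they took the answer to be negative, because of an attack in [CNSS23].

> **Question 1.** Is there a generic wrapper whose overhead depends on $r$ rather than on $t$?

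For general queries, per-key privacy is not enough. An analyst can ask one query about each of many keys, and then combine the slightly informative answers in a single query. This familiar attack has $r=2$ and overfits a noisy empirical mean.

### 1.3 Results overview

We answer Question 1 positively. Throughout, $\tilde O$ hides polylogarithmic factors in $t$, the inverse failure probability, the number of keys, and the ranges of entries and answers.

**ADA with bounded load (Section 3).** The *load* of a query sequence is the exponent with which it satisfies Hölder's inequality. It is at most $t$. It is at most $r$ if the queries are functions of independent coordinates, each read by at most $r$ queries. We show that $\tilde O(\sqrt r/\alpha^2)$ samples suffice for load $r$. The mechanism sees only the query values on its samples and is not told which coordinates are read.

The mechanism passes a candidate answer through $O(\log t)$ groups of samples, each of which may override it. We allow the early groups to be overfitted. A group of $m$ samples that overrides $N$ times leaks about $N/m$ bits. Under load $r$, that information can overfit it on only about $rN/m^2$ queries. So once $m\gg\sqrt r$, the number of overrides falls geometrically from group to group.

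**A generic wrapper (Sections 4 and 5).** One estimator has two guarantees.

- **Basic guarantee.** For any sketch with independent per-key randomness, $\tilde O(\sqrt r)$ copies suffice. For Gaussian sketches, $r$ can be replaced by the top eigenvalue of the Gram matrix of the normalized queries, which can be small even for dense queries.
- **Heavy keys.** For a composable sketch of $s$ bits, $\tilde O(\sqrt r+h+s)$ copies suffice even if every query contains $h$ keys that have exceeded participation $r$.

This gives robust sketches for all the families in the conjectures of [CSS25], and also for AMS. Our sketches consist of independent copies, so we do not claim an estimator for a single HyperLogLog array. For bottom-$k$ itself, [CSS25] has smaller logarithmic factors and charges a key only when it enters the sketch.

**A matching lower bound (Section 6).** For $\alpha^{-14}\le r\le t$, every black-box mechanism, with or without state, needs
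$$\Omega\big(\min\{\sqrt r/\alpha^2,\ \sqrt t/\alpha\}\big)$$
samples. Up to logarithmic factors, our mechanism attains the first term and [GLL+26] attains the second. In particular, their improvement from $\alpha^{-2}$ to $\alpha^{-1}$ has no black-box analogue in terms of $r$.

### 1.4 Additional related work

Checking one sample against a holdout, and paying only for disagreements, goes back to Dwork et al. [DFH+15]. The closest architecture to ours is that of [GLL+26], a hierarchy of sample blocks in which corrections become rarer at higher levels. There the blocks learn weights, and the goal is a better dependence on $\alpha$. Our levels keep no state, and the decay comes from the load.

We use information bounds on adaptive bias [RZ16], the leave-one-out analysis of Feldman and Steinke [FS18], and subsampling of copies [BKM+22, Bla23]. Concentration for non-adaptive read-$r$ families is due to Finner [Fin92] and Gavinsky et al. [GLSS15]. Our attack accumulates signed noise vectors, as do those of [CNSS23, CS26]. Its new step is to reuse them in sparse random subsets.

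Recent turnstile algorithms avoid the barrier by drawing new randomness along a single stream [GLW+26]. They do not provide a fixed, mergeable sketching map.

## 2 Preliminaries

### 2.1 ADA tools

A mechanism holds $k$ independent samples from a distribution $\mathcal D$ on $\Omega$. An analyst adaptively chooses queries $q_1,\dots,q_t:\Omega\to[0,1]$. The answers are *$\alpha$-accurate* if each is within $\alpha$ of $q_j(\mathcal D):=\mathbb E_{\mathcal D}\,q_j$. For a tuple $X$ of samples, $q(X)$ denotes the empirical mean.

A mechanism is *black-box* (called natural in [HU14]) if it learns only the values of each query on its samples. Over a product distribution, queries are *read-$r$* if each coordinate is read by at most $r$ of them. Analysts are computationally unbounded, and all maps are measurable.

### 2.2 Information tools

Information is measured in nats. We use the chain rule for KL divergence, the bound $\mathrm{KL}\le\chi^2$, the joint convexity of $\chi^2$, and two further facts.

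The first is the Donsker–Varadhan inequality. If $F$ is bounded and $X'$ is a copy of $X$ independent of $\Pi$, then
$$\mathbb E F(X,\Pi)\le I(X;\Pi)+\ln\mathbb E\,e^{F(X',\Pi)}.\tag{1}$$

The second is the leave-one-out bound (cf. [FS18]). Let $X$ have independent entries, and let $Q_i$ be any law for $\Pi$ that depends only on $X_{-i}$. For every index set $T$,
$$I(X_T;\Pi)\le\sum_{i\in T}I(X_i;\Pi\mid X_{-i})\le\sum_{i\in T}\mathbb E\,\mathrm{KL}(P_{\Pi\mid X}\,\|\,Q_i).\tag{2}$$
The first step is the chain rule together with independence. The second holds because $Q_i=P_{\Pi\mid X_{-i}}$ minimizes the expected divergence.

## 3 ADA with bounded load

**Definition 3.1.** Random variables $Y_1,\dots,Y_t$ have *load $r$*, where $r\ge1$, if for all nonnegative functions $f_j$,
$$\mathbb E\prod_j f_j(Y_j)^{1/r}\le\prod_j\big(\mathbb E f_j(Y_j)\big)^{1/r}.$$
An analyst has load $r$ if every query sequence it can produce has load $r$, when viewed as fixed functions of one fresh sample from $\mathcal D$.

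The following facts are standard.

**Lemma 3.2 (Load bounds).**

(a) Replacing each variable by a function of it preserves load $r$. Listing each variable $\nu$ times gives load $r\nu$.

(b) If $(Y_j)$ and $(Y'_j)$ are independent sequences of load $r$, then the pairs $(Y_j,Y'_j)$ have load $r$.

(c) Read-$r$ functions of independent coordinates have load $r$ [Fin92].

(d) Jointly Gaussian standard normal variables with covariance matrix $\preceq rI$ have load $r$ [CDP15, Theorem 1(i)].

*Proof.* The first claim in (a) is immediate. For the second, apply the definition to the geometric mean of the $\nu$ functions of $Y_j$, and then apply Hölder's inequality. For (b), apply the definition to $Y'$ with $Y$ fixed, and then to $Y$ with the functions $y\mapsto\mathbb E f_j(y,Y'_j)$. With one coordinate, (c) is Hölder's inequality, because at most $r$ variables are nonconstant. The general case follows from (b) and (a). Part (d) is the cited form of the Brascamp–Lieb inequality. ∎

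### 3.1 The cascade

Let $\sigma(z)=1/(1+e^{-z})$. Both $\ln\sigma$ and $\ln\sigma'$ are $1$-Lipschitz, and $\sigma(z)/(1-\sigma(z))=e^z$. For $\alpha,\beta\in(0,1)$, set
$$L=\lceil\log_2(4t/\beta)\rceil,\quad b=\frac{\alpha}{9(L+1)},\quad \Lambda=11\sqrt r+L,\quad m=\Big\lceil\frac{4\Lambda}{b^2}\Big\rceil,\quad\gamma=\frac1{mb^2}.$$
Note that $b\le1/27$ and $\gamma\le1$. Split $k=Lm$ samples into *levels* $X_\ell=(X_{\ell,1},\dots,X_{\ell,m})$.

> **Algorithm 1: `Cascade`$(q)$**
>
> Set $a_0\gets0$. For $\ell=1,\dots,L$:
>
> 1. Put each $i\in[m]$ in a set $J$ independently with probability $\gamma$.
> 2. Set $y\gets b^2\sum_{i\in J}q(X_{\ell,i})$.
> 3. With probability $\sigma(|a_{\ell-1}-y|/b-9\ell)$, *override*: draw $a_\ell\sim\mathcal N(y,b^2)$. Otherwise set $a_\ell\gets a_{\ell-1}$.
>
> Return $a_L$.

The mechanism is black-box and stateless. It evaluates each query on $L/b^2=O(L^3/\alpha^2)$ samples in expectation.

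**Theorem 3.3 (Cascade guarantee).** Algorithm 1 uses
$$k=O\big(\alpha^{-2}L^3(\sqrt r+L)\big)$$
samples. For every $\mathcal D$ and every analyst of load $r$, its $t$ answers are $\alpha$-accurate with probability at least $1-\beta$.

### 3.2 Analysis of the cascade

By fixing its coins, we may assume that the analyst is deterministic. The *message* of level $\ell$ on a query is $a_\ell$ if it overrides and $\bot$ otherwise. Let $\Pi$ be the list of all messages of all levels. It determines all queries and candidates.

Level $\ell$ is *off* on $q$ if $|q(X_\ell)-q(\mathcal D)|>b$. For each query and each $1\le\ell\le L+1$, define
$$P_\ell=\sigma\big(|a_{\ell-1}-q(\mathcal D)|/b-9\ell\big).$$
This is the override probability of a level that knows the true mean. We track three expected totals over the $t$ queries:

- $N_\ell$ is the expected number of overrides by level $\ell$.
- $B_\ell$ is the expected number of queries on which level $\ell$ is off.
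- $M_\ell$ is the expected sum of the values $P_\ell$.

**Lemma 3.4 (Leakage is charged to overrides).** $I(X_\ell;\Pi)\le N_\ell/\Lambda$.

*Proof.* Fix the incoming candidate. Let $K_y$ be the law of the message given $y$, and let $p(y)$ be the override probability. Suppose $|y'-y|=\delta b$ with $\delta\le b$, and write $p=p(y)$ and $p'=p(y')$. The Lipschitz properties give $p'\le e^bp$ and $|p'-p|\le be^bp(1-p)$. Hence
$$\chi^2(K_{y'}\|K_y)=\frac{(p'-p)^2}{p(1-p)}+\frac{p'^2}{p}\big(e^{\delta^2}-1\big)\le b^2e^{2b}\big(1+e^{b^2}\big)p.\tag{3}$$

Apply (2), taking $Q_i$ to be the law of $\Pi$ when level $\ell$ never puts $i$ in $J$. In the chain rule for KL, only steps of level $\ell$ contribute. Consider one such step, conditioned on all samples and all earlier messages.

Let $y$ be the value in line 2 with $i$ omitted, and let $y'=y+b^2q(X_{\ell,i})$. The reference law of the message is $Q=\mathbb EK_y$. The true law is $(1-\gamma)Q+\gamma Q'$, where $Q'=\mathbb EK_{y'}$. The KL divergence of the step is therefore at most
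$$\gamma^2\chi^2(Q'\|Q)\le\gamma^2\,\mathbb E\chi^2(K_{y'}\|K_y)\le3\gamma^2b^2\Pr[\text{override}].$$
The last step uses (3), the bound $p(y)\le e^bp(y')$, and $e^{3b}(1+e^{b^2})\le3$. Summing over queries and over $i\in[m]$ gives $3m\gamma^2b^2N_\ell=3N_\ell/(mb^2)\le N_\ell/\Lambda$. ∎

**Lemma 3.5 (Overfitting is charged to leakage).** With $\eta=4te^{-\Lambda}$,
$$B_\ell\le\frac r\Lambda I(X_\ell;\Pi)+\eta.$$

*Proof.* Let $F(X_\ell,\Pi)$ be $\Lambda/r$ times the number of queries on which level $\ell$ is off. Fix a transcript and draw a fresh level $X'\sim\mathcal D^m$. By Hoeffding's inequality, $X'$ is off on a given query with probability at most $2e^{-2\Lambda}$. By Lemma 3.2(a,b), the indicators of these events have load $r$. Thus
$$\mathbb E\,e^{F}=\mathbb E\prod_j\big(e^{\Lambda\mathbf 1[X'\text{ is off on }q_j]}\big)^{1/r}\le(1+2e^{-\Lambda})^{t/r}.$$
Now (1) gives $(\Lambda/r)B_\ell\le I(X_\ell;\Pi)+2te^{-\Lambda}/r$, and $\Lambda\ge1$. ∎

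**Lemma 3.6 (Overrides are charged to overfitting).**
$$N_\ell\le15M_\ell+B_\ell\qquad\text{and}\qquad M_{\ell+1}\le M_\ell/4+B_\ell.$$

*Proof.* Condition on the samples and on everything before level $\ell$ acts on a query $q$. If the level is off, the query contributes at most $1$ to each left side, which $B_\ell$ covers.

Suppose it is not off, and put $\Delta=|y-q(\mathcal D)|/b$. We have
$$\frac{y-q(X_\ell)}b=b\sum_i(\mathbf 1[i\in J]-\gamma)\,q(X_{\ell,i}).$$
The summands are independent, centered and bounded by $b$. Their total variance is at most $m\gamma b^2=1$. Since $e^z\le1+z+z^2$ for $|z|\le1$, the sum has moment generating function at most $e^{\lambda^2}$ for $|\lambda|\le2$. Therefore
$$\mathbb Ee^{\Delta}\le2e^2\le15,\qquad\mathbb Ee^{2\Delta}\le2e^6.$$
The override probability $p$ satisfies $p\le e^\Delta P_\ell$. This proves the first bound.

For the second, use $P_{\ell+1}\le\exp(|a_\ell-q(\mathcal D)|/b-9\ell-9)$ and condition on $y$. If the level does not override, then $P_{\ell+1}\le e^{\Delta-9}p/(1-p)$. If it overrides, the expectation of $P_{\ell+1}$ is at most $e^{\Delta-9}$, because $\mathbb Ee^{|\mathcal N(0,1)|}\le4\le e^{9\ell}$. Hence
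$$\mathbb E[P_{\ell+1}\mid y]\le2e^{\Delta-9}p\le2e^{2\Delta-9}P_\ell.$$
Averaging over $y$ gives at most $4e^{-3}P_\ell\le P_\ell/4$. ∎

*Proof of Theorem 3.3.* Since $r/\Lambda^2\le1/120$, the three lemmas give
$$B_\ell\le\frac{15M_\ell+B_\ell}{120}+\eta.$$
So $B_\ell\le M_\ell/4+2\eta$, and then $M_{\ell+1}\le M_\ell/2+2\eta$. As $M_1\le t$, we get $M_{L+1}\le2^{-L}t+4\eta$.

An answer with error above $\alpha=9(L+1)b$ has $P_{L+1}\ge1/2$. By Markov's inequality, such an answer occurs with probability at most
$$2M_{L+1}\le2^{1-L}t+32te^{-\Lambda}\le\beta.\qquad∎$$

## 4 The generic wrapper

### 4.1 Sketches and standard estimators

Let $A(x,\rho)$ be the answer of a non-robust sketch and estimator on input $x$ with randomness $\rho$. Answers lie in a sorted grid, which we identify with $\{1,\dots,2^\nu\}$. For each $x$ the correct answers form an interval, and $A(x,\rho)$ is correct with probability at least $2/3$.

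The sketch has *per-key randomness* if $\rho=(\rho_1,\dots,\rho_n)$ has independent entries and $A(x,\rho)$ depends only on the entries of the keys that participate in $x$. As in [CSS25], hash values are modeled as fully independent. Examples include:

- MinHash sketches, including HyperLogLog and weighted bottom-$k$ samples;
- sketches for concave sublinear and capping statistics [Coh17], where $\rho_i$ includes the coins used for the elements of key $i$;
- norm and inner-product estimates from linear sketches with independent columns, such as AMS, CountSketch and $p$-stable sketches.

### 4.2 Basic robust estimator

Draw $k$ independent seeds and sketch every input with all of them. The combined sketch is composable or linear whenever the original is. We treat the seeds as the samples of `Cascade`, run with accuracy $1/10$, load $r\nu$ and $t\nu$ queries. From now on $L=\lceil\log_2(4t\nu/\beta)\rceil$.

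> **Algorithm 2: `RobustAnswer`$(x)$**
>
> Set $\mathit{lo}\gets1$ and $\mathit{hi}\gets2^\nu+1$. Repeat $\nu$ times:
>
> 1. Set $\tau\gets(\mathit{lo}+\mathit{hi})/2$ and $q(\rho)\gets\mathbf 1[A(x,\rho)\ge\tau]$.
> 2. If `Cascade`$(q)\ge1/2$, set $\mathit{lo}\gets\tau$. Otherwise set $\mathit{hi}\gets\tau$.
>
> Return $\mathit{lo}$.

The algorithm needs only the sketches of $x$, and it decodes $O(\nu L^3)$ of them in expectation. Since it has no state, many servers can answer queries without coordinating.

**Theorem 4.1 (Basic robust estimator guarantee).** Suppose that for every sequence $x_1,\dots,x_t$ the adversary can produce, the variables $A(x_j,\rho)$ have load $r$ under a fresh $\rho$. Then with
$$k=O\big(L^3(\sqrt{r\nu}+L)\big)$$
copies, all answers are correct with probability at least $1-\beta$. The hypothesis holds whenever the sketch has per-key randomness and each key participates in at most $r$ queries.

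*Proof.* By Lemma 3.2(a), the threshold queries have load $r\nu$. By Theorem 3.3, with probability at least $1-\beta$ all are answered within $1/10$. On this event the search maintains
$$\Pr_\rho[A(x,\rho)\ge\mathit{lo}]\ge0.4,\qquad\Pr_\rho[A(x,\rho)<\mathit{hi}]\ge0.4.$$
It ends with $\mathit{hi}=\mathit{lo}+1$. Incorrect answers have total probability at most $1/3$. So some correct answer is at least $\mathit{lo}$ and some correct answer is at most $\mathit{lo}$, which makes $\mathit{lo}$ correct. The last claim is Lemma 3.2(c). ∎

**Corollary 4.2 (Dense queries).** A Gaussian sketch with $\tilde O(\sqrt r/\varepsilon^2)$ rows gives $(1\pm\varepsilon)$ estimates of the $\ell_2$ norms of $t$ adaptive nonzero vectors with polynomially bounded integer entries, provided that
$$\sum_j\frac{x_jx_j^\top}{\|x_j\|_2^2}\preceq rI.$$

*Proof.* For one Gaussian row $g$, the covariance matrix of the variables $\langle g,x_j\rangle/\|x_j\|_2$ has the same nonzero eigenvalues as the displayed sum. By Lemma 3.2(d,b,a), the standard estimates from $O(\varepsilon^{-2})$ rows have load $r$. Apply Theorem 4.1. ∎

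For example, polylogarithmically many rows suffice at constant accuracy for $n$ adaptively chosen orthogonal vectors.

## 5 Robust estimator with heavy keys

Skewed workloads have a few keys that appear in most queries. For composable sketches, the same estimator tolerates them without identifying them.

Let the inputs be $x\in\Sigma^n$, where $\Sigma$ is finite and $x_i=0$ means that key $i$ is absent. Suppose
$$S_\rho(x)=\bigoplus_{i:\,x_i\ne0}\phi_i(x_i,\rho_i),\qquad A(x,\rho)=\mathrm{Est}(S_\rho(x)).$$
Here the $\rho_i$ are independent, and $\oplus$ is an associative, commutative operation with identity on $s$-bit strings. Neither $\oplus$ nor $\mathrm{Est}$ depends on $\rho$.

A key of a query is *heavy* if it participated in at least $r$ earlier queries, and *light* otherwise. The *heavy part* of the query is its restriction to its heavy keys.

**Theorem 5.1 (Heavy keys).** Suppose every heavy part belongs to a family $\mathcal H$ fixed in advance. Increase $\Lambda$ by $\ln(2^{s+\nu}|\mathcal H|)$. Then Algorithm 2 uses
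$$k=O\big(L^3(\sqrt{r\nu}+L+s+\nu+\log|\mathcal H|)\big)$$
copies, and all answers are correct with probability at least $1-\beta$. In particular, if each query has at most $h$ heavy keys, one can take $\log|\mathcal H|\le h\log(n|\Sigma|)$.

The proof is in Appendix A. The heavy keys may be chosen adaptively and may differ from query to query.

For cardinality and for $\ell_p$ norms with $0<p\le2$, at constant accuracy and with polynomially bounded integer entries, $s$ is polylogarithmic. The total size is then $\tilde O(\sqrt r+h)$.

The AMS attack of [CNSS23] uses one shared key and disjoint tails, so it has $h=1$ and $r=2$. It produces a vector with a biased sketch, and its authors note that this does not exclude estimators that handle the vector correctly. Theorem 5.1 supplies such an estimator, with polylogarithmically many AMS rows, for all bounded integer queries of this shape.

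## 6 Lower bounds

The attacks of [CNS+24, CS26] use $\tilde O(k)$ keys and $\tilde O(k^2)$ queries. They are therefore permitted as soon as either $h$ or $\sqrt r$ exceeds $k$ by a polylogarithmic factor. For the sketch classes they cover, neither term of $\tilde O(\sqrt r+h)$ can be improved. (The attack of [CS26] uses real entries.)

Our last result shows that Theorem 3.3 is also tight in its dependence on accuracy.

**Theorem 6.1 (Black-box lower bound).** Let $\alpha$ be smaller than an absolute constant, and let $\alpha^{-14}\le r\le t$. Suppose a black-box mechanism, possibly stateful, is $\alpha$-accurate with probability at least $1/2$ against every analyst that asks at most $t$ read-$r$ queries over independent standard Gaussian coordinates. Then it uses
$$k=\Omega\big(\min\{\sqrt r/\alpha^2,\ \sqrt t/\alpha\}\big)$$
samples.

The proof is in Appendix B.

## Conclusion

For sketches with per-key randomness, the cost of adaptivity is governed by how often keys are reused. The total number of queries enters only through logarithms. We have not optimized these logarithms or the constants, and a practical version would need to.

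Two further questions remain. One is whether a generic wrapper can charge a key only when it affects the sketch, as the bottom-$k$ analysis of [CSS25] does. The other is whether a mechanism that can inspect the queries can beat Theorem 6.1.

## Appendix A: Analysis with heavy keys

We prove Theorem 5.1. A key can be light in one query and heavy in a later one, so we first need an ordered form of Finner's inequality.

**Lemma A.1.** Let $Y_1,\dots,Y_n$ be independent. For $j\in[T]$, let $f_j\ge0$ depend on the coordinates in $H_j\cup V_j$, where $H_j\subseteq[n_j]$ and $V_j\cap[n_j]=\emptyset$ for some $n_j$. Suppose each coordinate lies in at most $R$ of the sets $V_j$, and that $\mathbb E[f_j\mid Y_{H_j}]\le C$ always. Then
$$\mathbb E\prod_jf_j^{1/R}\le C^{T/R}.$$

*Proof.* Define $f_j^{(i)}=\mathbb E[f_j\mid Y_1,\dots,Y_i]$ for $i>n_j$, and $f_j^{(i)}=C$ for $i\le n_j$. The hypotheses give
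$$f_j\le f_j^{(n)},\qquad\mathbb E_{Y_i}f_j^{(i)}\le f_j^{(i-1)},\qquad f_j^{(0)}=C.$$
The function $f_j^{(i)}$ depends on $Y_i$ only if $i\in V_j$, which holds for at most $R$ indices $j$. Hölder's inequality therefore gives
$$\mathbb E_{Y_i}\prod_j\big(f_j^{(i)}\big)^{1/R}\le\prod_j\big(f_j^{(i-1)}\big)^{1/R}.$$
Apply this for $i=n,\dots,1$. ∎

*Proof of Theorem 5.1.* Put $T=t\nu$ and $R=r\nu$. The load was used only in Lemma 3.5, and the other steps remain valid when $\Lambda$ increases. So it suffices to prove
$$B_\ell\le(R/\Lambda)\,I(X_\ell;\Pi)+4Te^{-\Lambda}.\tag{4}$$

For a threshold query $q_j$, let $H_j$ and $V_j$ be the heavy and light keys of its input. Let $g_j=\mathbb E[q_j\mid\rho_{H_j}]$, so that $g_j(\mathcal D)=q_j(\mathcal D)$. If level $\ell$ is off on $q_j$, then one of the following holds:
$$\text{(i)}\ \ |g_j(X_\ell)-g_j(\mathcal D)|>b/2,\qquad\text{(ii)}\ \ |q_j(X_\ell)-g_j(X_\ell)|>b/2.$$

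*Events of type (i).* The sketch of the light part is independent of $\rho_{H_j}$. Averaging over its value $z$ shows that $g_j$ is a convex combination of the functions
$$\rho\mapsto\mathbf 1[\mathrm{Est}(S_\rho(v)\oplus z)\ge\tau],\qquad v\in\mathcal H,\ z\in\{0,1\}^s,\ \tau\in[2^\nu].$$
This is a fixed family of at most $e^\Lambda$ functions. By Hoeffding's inequality, each deviates on $X_\ell$ by more than $b/2$ with probability at most $2e^{-2\Lambda}$. So the expected number of events of type (i) is at most $2Te^{-\Lambda}$.

*Events of type (ii).* Fix a transcript and draw a fresh level $X'$. Let $Y_i$ collect the randomness of key $i$ in its $m$ seeds. Let $f_j=e^\Lambda$ if (ii) holds for $X'$, and $f_j=1$ otherwise. Hoeffding's inequality, conditioned on $Y_{H_j}$, gives $\mathbb E[f_j\mid Y_{H_j}]\le1+2e^{-\Lambda}$.

Order the keys by the time of their $r$th participation, placing last those that never reach it. In every query, the heavy keys precede the light keys in this order. Also, each key is light in at most $R$ threshold queries. Lemma A.1 now gives
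$$\mathbb E\prod_jf_j^{1/R}\le(1+2e^{-\Lambda})^{T/R}.$$
Applying (1) as in Lemma 3.5, the expected number of events of type (ii) in the real interaction is at most $(R/\Lambda)I(X_\ell;\Pi)+2Te^{-\Lambda}$. Adding the two bounds proves (4). ∎

## Appendix B: Proof of the lower bound

We prove Theorem 6.1. Let $R=\min\{r/4,\alpha^2t\}$, so $R\ge\alpha^{-12}$. We show that $k=\Omega(\sqrt R/\alpha^2)$.

We may assume $k\le\sqrt R/\alpha^2$, which implies $k\le R^{2/3}$. By asking fewer queries, we may also assume $t=\lceil R/\alpha^2\rceil\le R^2$. Put $\lambda=R/t\le\alpha^2$ and $\delta=R^{-1/2}$. Let $\Phi$ and $\varphi$ be the standard normal distribution function and density.

**The attack.** In round $j$ the analyst holds signs $\xi_1,\dots,\xi_{j-1}$. It draws $\theta\sim\mathcal N(0,1)$ and $c$ uniform on $[-1,1]$. For each $i<j$ it sets $w_i=w_i^+-w_i^-$, where the $w_i^\pm$ are Poisson with means $\lambda(1\pm c)/2$ and are independent given $c$. It asks
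$$q_j(x)=\Phi\Big(\theta+x_j+\delta\sum_{i<j}w_i\xi_ix_i\Big).$$
On receiving the answer $a$, it draws $\xi_j\in\{\pm1\}$ with mean $\tanh((a-g(\theta))/\alpha)$, where
$$g(\theta)=\Phi\Big(\theta\big/\sqrt{2+(j-1)/t}\Big).$$

**Participation and accuracy.** The number of later queries that read a given coordinate is dominated by a Poisson variable of mean $R$. So, except with probability $te^{-R}\le0.01$, every coordinate is read at most $1+3R\le r$ times. The actual analyst stops before exceeding $r$. We analyze the unstopped process, whose answers are all accurate with probability at least $0.49$.

The true mean is $q_j(\mathcal D)=\Phi\big(\theta/\sqrt{2+\delta^2\sum_iw_i^2}\big)$. Given $c$, the variable $\delta^2\sum_iw_i^2$ has mean $(1+\lambda c^2)(j-1)/t$ and variance $O(1/R)$. By Chebyshev's inequality, $|q_j(\mathcal D)-g(\theta)|\le\alpha$ with probability at least $0.99$. Hence in every round
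$$\Pr\big[\,|a-g(\theta)|\le2\alpha\ \text{ and }\ |\theta|\le2\,\big]\ge0.4.\tag{5}$$

**Notation.** Let $Z_j\in\mathbb R^k$ list coordinate $j$ of the $k$ samples. Put $u_j=\xi_jZ_j$ and $U_j=u_1+\dots+u_j$. In round $j$, the mechanism sees a function of
$$\theta\mathbf 1+v+Z_j,\qquad\text{where }v=\delta\sum_{i<j}w_iu_i.$$
Condition on $Z_1,\dots,Z_{j-1}$ and on the earlier rounds, including the mechanism's state. Then $Z_j$ is still standard Gaussian, and it is independent of $(\theta,c,v)$.

Let $G(z)\in[-1,1]$ be the mean of $\xi_j$ when $v+Z_j=z$, averaged over $\theta$ and the answer. Let $F(v)=\mathbb E\,G(v+Z)$ for a standard Gaussian $Z$. Then $F$ is smooth, $|F|\le1$, and
$$\nabla F(v)=\mathbb E[G(v+Z)Z]=\mathbb E[u_j\mid v].\tag{6}$$

**Claim B.1 (Accuracy forces drift).** $\mathbb E\langle u_j,\mathbf 1\rangle=\Omega(1/\alpha)$.

*Proof.* Let $a_\theta$ be the answer on $\theta\mathbf 1+v+Z$. A change of variables gives
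$$F(v+h\mathbf 1)=\int\varphi(\theta-h)\,\mathbb E\tanh\frac{a_\theta-g(\theta-h)}\alpha\,d\theta.$$
Differentiate at $h=0$, use (6), and average over $v$ and the past:
$$\mathbb E\langle u_j,\mathbf 1\rangle=\mathbb E\Big[\theta\tanh\frac{a-g(\theta)}\alpha\Big]+\frac1\alpha\,\mathbb E\Big[g'(\theta)\operatorname{sech}^2\frac{a-g(\theta)}\alpha\Big].$$
The first term is at least $-1$. The second integrand is nonnegative, and on the event in (5) it is at least a positive absolute constant. ∎

**Claim B.2 (Steps are nearly orthogonal to the past).** $\mathbb E\langle u_j,U_{j-1}\rangle\le O(t/\sqrt R)$.

*Proof.* Condition on the past as above. For a Poisson variable $w$ of mean $\mu$ and bounded $f$, we have $\frac d{d\mu}\mathbb Ef(w)=\mathbb E[f(w+1)-f(w)]$. Therefore
$$\frac d{dc}\,\mathbb E[F(v)\mid c]=\lambda\sum_{i<j}\mathbb E\Big[\frac{F(v+\delta u_i)-F(v-\delta u_i)}2\,\Big|\,c\Big].\tag{7}$$
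Since $|F|\le1$, the average of the left side over $c\in[-1,1]$ is at most $1$.

Define $\psi_u(z)=e^{-\delta^2\|u\|^2/2}\sinh(\delta\langle u,z\rangle)-\delta\langle u,z\rangle$. Shifting the Gaussian density gives
$$\frac{F(v+\delta u)-F(v-\delta u)}2=\delta\langle\nabla F(v),u\rangle+\mathbb E[G(v+Z)\psi_u(Z)].$$
The Gaussian moment generating function gives $\mathbb E[\psi_u(Z)\psi_{u'}(Z)]=\sinh x-x$, where $x=\delta^2\langle u,u'\rangle$. Substitute into (7), and use (6), $|G|\le1$ and Cauchy–Schwarz. After averaging over the past,
$$\lambda\delta\,\mathbb E\langle u_j,U_{j-1}\rangle\le1+\lambda\Big(\sum_{i,i'<j}\mathbb E\,|\sinh x_{ii'}-x_{ii'}|\Big)^{1/2}.\tag{8}$$
Here $x_{ii'}=\langle Z_i,Z_{i'}\rangle/R$. The signs $\xi_i$ drop out under the absolute value.

We have $|\sinh x-x|\le|x|^3e^{|x|}$ and $\mathbb Ee^{2|x_{ii'}|}\le(1-4/R)^{-k/2}=O(1)$. Also, $\mathbb Ex_{ii'}^6$ is $O(k^6/R^6)$ for $i=i'$ and $O(k^3/R^6)$ otherwise. By Cauchy–Schwarz, the square of the last term in (8) is at most
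$$\frac{R^2}{t^2}\cdot O\Big(\frac{tk^3}{R^3}+\frac{t^2k^{3/2}}{R^3}\Big)=O\Big(\frac{k^3}{Rt}+\frac{k^{3/2}}R\Big)=O(1),$$
since $k^{3/2}\le R\le t$. The claim follows from $\lambda\delta=\sqrt R/t$. ∎

*Proof of Theorem 6.1.* By Claim B.1,
$$\mathbb E\|U_t\|^2\ge\frac{(\mathbb E\langle U_t,\mathbf 1\rangle)^2}k=\Omega\Big(\frac{t^2}{\alpha^2k}\Big).$$
By Claim B.2 and $k\le\sqrt R/\alpha^2\le t/\sqrt R$,
$$\mathbb E\|U_t\|^2=tk+2\sum_j\mathbb E\langle u_j,U_{j-1}\rangle\le O\Big(\frac{t^2}{\sqrt R}\Big).$$
Comparing the two bounds gives $k=\Omega(\sqrt R/\alpha^2)=\Omega(\min\{\sqrt r/\alpha^2,\sqrt t/\alpha\})$. ∎
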